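\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dg}{dg}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathbb J}
\newcommand{\ii}{\mathbf i}
\newcommand{\be}{\mathbf e}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
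\newcommand{\sA}{\mathsf A}
\newcommand{\sd}{\mathsf d}
\newcommand{\sw}{\mathsf w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Delocalization for random band matrices with an arbitrary variance profile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random band matrix, local semicircle law, delocalization, Dirichlet form,
effective resistance}

\begin{abstract}
We study $N\times N$ Hermitian matrices with independent centered entries, real or complex,
whose variances form an arbitrary doubly stochastic matrix $S$. We prove the entrywise local
semicircle law at $E+\ii\eta$ whenever the size of the entries, and the expected number of
returns up to time $1/\eta$ of the random walk generated by $S$, are at most $(\log N)^{-C}$.
The energy $E$ ranges over the bulk, except near $0$ when $S$ is almost bipartite. For $W$
blocks of size $M$ on a graph of effective resistance $O(W^\gamma)$, complete delocalization
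follows for $M\ge W^\gamma(\log N)^C$, without any moment matching. Bao and Erd\H{o}s required
$M\gg W^{4+2\gamma}$. On a torus of any dimension $\sd\ge2$, a band width $(\log N)^C$ is
enough.
\end{abstract}

\maketitle

\section{Introduction}

A quantum particle in a disordered medium with $N$ sites is modelled by a Hermitian matrix
$H=(h_{xy})$ of independent centered hopping amplitudes. If the variances
$S_{xy}=\E|h_{xy}|^2$ have unit row sums, they also define a classical random walk on the
sites. Quantum interference arises from closed paths, so one expects the particle to follow
the walk for as long as the walk is unlikely to have returned to its starting point. If this
remains true up to time $N$, the inverse level spacing, the eigenvectors should be extended.
For a matrix of band width $\sw$ on a $\sd$-dimensional torus, the predicted thresholds are
$\sw\sim\sqrt N$ for $\sd=1$ \cite{FM}, $\sw\sim\sqrt{\log N}$ for $\sd=2$, and $\sw\sim1$ for
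$\sd\ge3$.

The usual way to prove delocalization is to bound the Green's function $G(z)=(H-z)^{-1}$ for
$\eta=\Im z$ close to $1/N$. For a general profile with $S_{xy}\le1/M$, the local semicircle
law of \cite{EKYY} does this for $\eta\gg1/M$ only. Bao and Erd\H{o}s \cite{BE} reached
$\eta\gg1/N$ by supersymmetry, for matrices made of $W\times W$ blocks of size $M$ and indexed
by a general weighted graph with effective resistances $O(W^\gamma)$. They assumed that
$M\ge W^{4+2\gamma+\varepsilon}$, that four moments of the entries agree with those of a
complex Gaussian, and that $|\Re z|<\sqrt2$.

The later progress concerns tori. For $\sd=1$, Yau and Yin \cite{YY} treated Gaussian block
matrices with $\sw\ge N^{1/2+\varepsilon}$, and Erd\H{o}s and Riabov \cite{ER} allowed general
entries and one-dimensional profiles. Drogin \cite{Dr} proved localization for $\sw\ll\sqrt N$,
and Ghosal and Remy \cite{GR} analyzed the critical window. For complex Gaussian block
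matrices, delocalization for $\sw\ge N^\varepsilon$ is due to \cite{D2} in $\sd=2$ and to
\cite{D3} in $\sd\ge3$. Lai and Yang \cite{LY} lowered the condition to
$\sw\ge(\log N)^{1+\varepsilon}$ in $\sd=2$, and left polylogarithmic band widths in $\sd\ge3$
to future work. Gaussian power-law profiles were treated in \cite{FYY}. These results rely on
the spatial structure of the particular walk.

Here we prove the random walk criterion itself, up to powers of $\log N$, with no geometric
hypothesis and for general entries. On general graphs this removes the three restrictions of
\cite{BE} listed above. On tori it gives, to our knowledge for the first time, delocalization
at polylogarithmic band width for $\sd\ge3$, and for non-Gaussian or real entries for $\sd\ge2$.

\subsection{Matrix model}
Let $H=(h_{xy})$ be an $N\times N$ Hermitian matrix whose entries $h_{xy}$, $x\le y$, are
independent and centered. Nothing is assumed about $\E h_{xy}^2$, so both symmetry classes are
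included. For $z=E+\ii\eta$ with $\eta>0$ we write
\[
S_{xy}:=\E|h_{xy}|^2,\quad L:=1-S,\quad G:=(H-z)^{-1},\quad P_{xy}:=|G_{xy}|^2,\quad
\ell:=\log N .
\]
Let $m=m(z)$ be the solution of $z+m=-1/m$ with $\Im m>0$, and let
$\|A\|_{\max}:=\max_{x,y}|A_{xy}|$.

\subsection{Assumptions and main results}

\begin{assu}[On $S$]\label{a.S}
We have $\sum_yS_{xy}=1$ for every $x$.
\end{assu}

\begin{assu}[On distribution]\label{a.h}
There is a deterministic $b=b_N$ such that $|h_{xy}|\le b$ for all $x,y$.
\end{assu}

Thus $S_{xy}\le b^2$ and $b\ge N^{-1/2}$. Unbounded entries are covered by Remark
\ref{r.trunc}. Our control parameter is
\begin{equation}\label{g}
\Psi(\eta):=\sqrt{g(\eta)+b^2},\qquad
g(\eta):=\max_x\Big(\frac{S^2}{\eta+L}\Big)_{xx}=\max_x\sum_{k\ge2}\frac{(S^k)_{xx}}{(1+\eta)^{k-1}} .
\end{equation}
The function $g$ counts the returns of the walk up to time $1/\eta$. Separating the constant
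eigenvector of $S$ shows that $g(\eta)\ge1/(N\eta)$. If $S$ is irreducible and $L^+$ is the
pseudoinverse of $L$, it also gives
\begin{equation}\label{gR}
g(\eta)\le\frac1{N\eta}+\cR,\qquad \cR:=\max_x(S^2L^+)_{xx}.
\end{equation}
For $\kappa\in(0,1)$, the set of admissible energies is
\[
I_\kappa:=\begin{cases}\{E:|E|\le2-\kappa\}&\text{if }\operatorname{Spec}S\subset[-1+\kappa,1],\\
\{E:\kappa\le|E|\le2-\kappa\}&\text{otherwise.}\end{cases}
\]

\begin{thm}[Local semicircle law]\label{t.law}
For $\kappa\in(0,1)$ and $D>0$ there is $N_0(\kappa,D)$ with the following property. Let
$N\ge N_0$, let Assumptions \ref{a.S} and \ref{a.h} hold, and let $E\in I_\kappa$ and
$\eta\in(0,1]$ satisfy $\Psi=\Psi(\eta)\le\ell^{-30}$. Then, with probability at least
$1-N^{-D}$,
\begin{align}
\max_{x,y}|G_{xy}-m\delta_{xy}|&\le\ell^4\Psi,\label{law}\\
\Big\|S\Big(P-\frac{|m|^2}{1-|m|^2S}\Big)S\Big\|_{\max}&\le\ell^{13}\Psi^{5/2}.\label{diff}
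\end{align}
\end{thm}

\begin{rem}[Sharpness]
Since $|m|^{-2}-1=\eta/\Im m$ and $\Im m\le1$, the deterministic term in \eqref{diff} has a
diagonal entry of size at least $(\Im m)g(\eta)$. On the other hand,
$(SPS)_{xx}\le\|G-m\|_{\max}^2+4b^2$. Hence, on the event of the theorem,
\[
\|G-m\|^2_{\max}\ge c_\kappa\, g(\eta)-5b^2 .
\]
So for every profile the term $g(\eta)$ in \eqref{law} is optimal up to logarithms, whenever it
dominates $b^2$.
\end{rem}

\begin{thm}[Complete delocalization]\label{t.del}
Let Assumptions \ref{a.S} and \ref{a.h} hold, let $N\ge N_0(\kappa,D)$, and suppose that
$\Psi(\eta)\le\ell^{-30}$ for some $\eta\in(0,1]$. With probability at least $1-N^{-D}$, every
normalized eigenvector $\mathbf u$ of $H$ with eigenvalue in $I_\kappa$ satisfies
$\|\mathbf u\|_\infty^2\le4\eta$. In particular, if $S$ is irreducible and
$\cR+b^2\le\ell^{-61}$, then
\begin{equation}\label{del}
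\|\mathbf u\|_\infty^2\le4\ell^{61}/N .
\end{equation}
\end{thm}

\begin{rem}\label{r.trunc}
In place of Assumption \ref{a.h}, suppose that for some constants $c_1,c_2>0$
\begin{equation}\label{tail}
\mathbb P\big(|h_{xy}|>s^{c_1}S_{xy}^{1/2}\big)\le c_2e^{-s},\qquad s>0 .
\end{equation}
Then both theorems hold with $b:=\ell^{2c_1+1}\|S\|_{\max}^{1/2}$, with an extra factor $2$ in
\eqref{law} and \eqref{diff}, and with $N_0$ depending also on $c_1,c_2$. If one only knows
that $\E|h_{xy}|^k\le C_kS_{xy}^{k/2}$ for all $k$, the same is true with
$b:=N^\varepsilon\|S\|_{\max}^{1/2}$ for any fixed $\varepsilon>0$.
\end{rem}

We now specialize to block band matrices. Let $N=MW$ and
$S=M^{-1}\tilde S\otimes\mathbf 1_M\mathbf 1_M^T$, where $\tilde S$ is a symmetric irreducible
stochastic $W\times W$ matrix. With $\tilde L:=1-\tilde S$, the largest effective resistance of
the network with conductances $\tilde S_{jk}$ is
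$\mathsf R:=\max_{j,k}\la\be_j-\be_k,\tilde L^+(\be_j-\be_k)\ra$.

\begin{cor}[Block band matrices]\label{c.block}
Assume \eqref{tail} and $M\ge(1+\mathsf R)\ell^{4c_1+63}$. Let $E\in I_\kappa$ and
$\ell^{61}/N\le\eta\le1$. For large $N$, with probability at least $1-N^{-D}$,
\[
\max_{x,y}|G_{xy}-m\delta_{xy}|\le\ell^{2c_1+6}\Big(\frac1{N\eta}+\frac{1+\mathsf R}M\Big)^{1/2},
\]
and \eqref{del} holds for all normalized eigenvectors with eigenvalue in $I_\kappa$.
\end{cor}

\begin{rem}
The resistance between $j$ and $k$ is the $(j,j)$ entry of the inverse of $\tilde L$ with row
and column $k$ deleted. Assumption 1.1 of \cite{BE} therefore gives $\mathsf R\le CW^\gamma$.
It also gives $\tilde S\ge0$, so that $I_\kappa=[-2+\kappa,2-\kappa]$. For the parameters
allowed in \cite{BE} one has $(1+\mathsf R)/M\le1/(N\eta)$. Hence Corollary \ref{c.block}
contains both main theorems of \cite{BE}. For a one-dimensional chain $\mathsf R\sim W$, and our
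condition is $M\ge\sqrt N\ell^C$, which is the localization threshold up to logarithms.
\end{rem}

\begin{exa}
Let $S$ be translation invariant on a $\sd$-dimensional torus with $N$ sites, and let
$1\le\sw\le N^{1/\sd}$. Suppose that $S_{xy}\le C\sw^{-\sd}$ and
$1-\widehat S(k)\ge c\min\{1,|\sw k|^\alpha\}$ for some $\alpha\in(0,2]$. Ordinary bands have
$\alpha=2$, and power-law bands have $\alpha<2$. By Parseval's identity,
\[
\cR\lesssim\sw^{-\sd}+\frac1N\sum_{0<|k|\le1/\sw}|\sw k|^{-\alpha}\lesssim
\begin{cases}\sw^{-\sd}&\sd>\alpha,\\ \sw^{-\sd}\ell&\sd=\alpha,\\
N^{\alpha-1}\sw^{-\alpha}&\sd=1<\alpha.\end{cases}
\]
Under \eqref{tail}, the bound \eqref{del} thus holds for $\sw\ge\ell^C$ if $\sd\ge\alpha$, and
for $\sw\ge N^{1-1/\alpha}\ell^C$ otherwise.
\end{exa}

\subsection{Outline of the proof strategy and novelties}
We build $H$ along a martingale $H_t$ and move the spectral parameter along a characteristic.
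This method was developed in \cite{SW} and brought to band matrices in \cite{DY,YY}. To leading
order the matrix $P$ solves the Riccati equation $\dot P=PSP$. That equation is unstable, and
the task is to control its errors without any spatial information. There are three ingredients.

\smallskip\noindent$\bullet$ (General entries) We realize each entry as the end point of a jump
martingale whose predictable quadratic variation is \emph{deterministic}. The cancellation
behind the Gaussian flow is then exact, and no Green's function comparison is needed. A
diffusive embedding of non-Gaussian entries appears in \cite{SW}, and a jump flow for
Bernoulli entries in the work of Henheik and Knowles \cite{HK}. Martingales with deterministic
bracket are classical \cite{Em}.

\smallskip\noindent$\bullet$ (Dirichlet form) By Ward's identity, $P$ determines a Laplacian
$K$, whose quadratic form is $\frac12\|[f,G]\|_{\HS}^2$. We show that $K$ stays within a factor
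$1+o(1)$ of a deterministic operator, by expressing the errors in its drift through two
commutators. Form bounds for this Laplacian, obtained from the flow of its pseudoinverse, were
introduced for the Anderson model in $\sd\ge3$ in \cite{OA}; see the account and further
results of Yang and Yin \cite{YaY}. What is new here is a time-dependent norm, built from $S$
alone, in which the linearized flow is a contraction for every $S$, together with the error
estimates in this norm.

\smallskip\noindent$\bullet$ (General profile) We pass from the form bound to the entries of
$SPS$ by the Nash-type inequality \eqref{nash}, whose only input is $g(\eta)$. Longer products
of resolvents are handled by Schatten norms of resolvent blocks, an idea of Lai and Yang
\cite{LY}. The last step, from $SPS$ to single entries of $G$, is the standard argument of
\cite{EKYY,EKYY2}.

\subsection{Notation and organization}
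A vector is identified with the corresponding diagonal matrix, and $\dg C$ is the vector of
diagonal entries of $C$. For vectors, $\|\cdot\|=\|\cdot\|_2$. For matrices, $\|\cdot\|$,
$\|\cdot\|_{\HS}$ and $\|\cdot\|_{(4)}$ are the operator, Hilbert--Schmidt and Schatten
$4$-norms, and $\Re C=(C+C^*)/2$, $\Im C=(C-C^*)/2\ii$. We set $\phi_x:=S\be_x$ and
$\nabla_{uv}f:=f_u-f_v$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on
$\kappa$ and $D$. An estimate holds \emph{with high probability} (w.h.p.) if, for each $D'$, it
holds with probability at least $1-N^{-D'}$ for large $N$, with constants depending also on $D'$.

Section \ref{s.cons} derives the other results from Theorem \ref{t.law}. Section \ref{s.flow}
constructs the flow, and Section \ref{s.pre} sets up a bootstrap. Sections
\ref{s.K}--\ref{s.entry} improve the bootstrap bounds, and Section \ref{s.proof} proves Theorem
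\ref{t.law}. Section \ref{s.com} lists what remains open.

\section{Proofs of Theorem \ref{t.del} and Corollary \ref{c.block}}\label{s.cons}

\begin{proof}[Proof of Theorem \ref{t.del}]
Since $1/(N\eta)\le g(\eta)\le1$, the set $I_\kappa$ has an $\eta$-dense subset of size $O(N)$.
Theorem \ref{t.law} gives $\max_x|G_{xx}(E+\ii\eta)|\le2$ at all its points simultaneously. If
the eigenvalue of $\mathbf u$ is within $\eta$ of $E$, the spectral theorem yields
$|\mathbf u(x)|^2\le2\eta\Im G_{xx}\le4\eta$. For \eqref{del}, take $\eta=\ell^{61}/N$ and use
\eqref{gR}.
\end{proof}

\begin{proof}[Proof of Remark \ref{r.trunc}]
Replace $h_{xy}$ by $0$ when $|h_{xy}|>\ell^{2c_1}S_{xy}^{1/2}$ (in the second case, when
$|h_{xy}|>N^{\varepsilon/2}S_{xy}^{1/2}$). The probability of a replacement is smaller than any
power of $1/N$, and so are the changes in the mean and variance of $h_{xy}/S_{xy}^{1/2}$. After
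centering and rescaling each entry, we obtain a matrix $H'$ with the same $S$ that satisfies
Assumption \ref{a.h}, and $\|H-H'\|\le N^{-10}$ w.h.p. As $\eta\ge1/N$, the two Green's
functions differ by at most $N^{-8}$. This transfers Theorem \ref{t.law} to $H$, and the
preceding proof applies unchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.block}]
We have $\cR=M^{-1}\max_j(\tilde S^2\tilde L^+)_{jj}\le M^{-1}\max_j\tilde L^+_{jj}$. Now
$\tilde L^+_{jj}$ is the value of the quadratic form of $\tilde L^+$ at
$W^{-1}\sum_k(\be_j-\be_k)$, so it is at most $\mathsf R$ by convexity. Hence
$\cR+b^2\le\ell^{4c_1+2}(1+\mathsf R)/M\le\ell^{-61}$. It remains to use \eqref{gR} and Remark
\ref{r.trunc}.
\end{proof}

\section{Martingale representation of the matrix}\label{s.flow}

From now on $z_*=E+\ii\eta_*$ is the spectral parameter of Theorem \ref{t.law}, and
$m=m(z_*)$, $g=g(\eta_*)$, $\Psi=\Psi(\eta_*)$. We have $\Im m\asymp|m|\asymp1$ and $|m|<1$. For
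$t\in[0,1]$ put
\[
z_t:=z_*+(1-t)m,\qquad\omega_t:=|m|^{-2}-t,\qquad\eta_t:=\Im z_t=\omega_t\Im m .
\]
Then $z_0=-1/m$ and $\omega_t=\omega_1+1-t$. Moreover,
\begin{equation}\label{om}
N^{-1}\le\eta_*\le\omega_1\le\omega_t\asymp\eta_t\lesssim1,\qquad\int_0^1\frac{dt}{\omega_t}\lesssim\ell .
\end{equation}

\subsection{Embedding of the entries}

\begin{lem}\label{l.emb}
Let $h$ be a centered complex random variable with $|h|\le b$, and let $n\ge1$. There is a
martingale $a_0=0,a_1,\dots,a_n$, with $|a_k|\le b$, such that $a_n$ has the law of $h$ and the
conditional variance of every increment equals $\E|h|^2/n$. It is real if $h$ is real.
\end{lem}

\begin{proof}
Let $\nu$ be a compactly supported law with mean $a$ and variance $\sigma^2$, and let
$0<\delta\le\sigma^2$. The mixture $(1-\theta)\nu+\theta\delta_x$ has variance
$(1-\theta)(\sigma^2+\theta|x-a|^2)$. Let $\theta(x)$ be the smallest $\theta\in[0,1]$ for which
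this equals $\sigma^2-\delta$. Then $\theta(x)\ge\delta/\sigma^2$. Draw $x$ from the probability
measure proportional to $\nu(dx)/\theta(x)$, and set $\nu':=\nu+\theta(x)(\delta_x-\nu)$. We have
$\E\nu'=\nu$, and $\nu'$ always has variance $\sigma^2-\delta$. By the law of total variance,
the mean $a'$ of $\nu'$ satisfies $\E a'=a$ and $\E|a'-a|^2=\delta$.

If $h\not\equiv0$, start from the law of $h$ and repeat this step $n$ times with
$\delta=\E|h|^2/n$. Let $a_k$ be the successive means. The last measure has variance zero, so it
is $\delta_{a_n}$, and its expectation is the law of $h$.
\end{proof}

Fix $n:=\lceil N^{2D+50}\rceil$. For each pair $e=\{u,v\}$ with $u\le v$, take such a martingale
$(a^e_k)$ for $h_{uv}$, and a Poisson clock $\mathsf n_e(t)$ of rate $n$, all independent. Define
the Hermitian matrix $H_t$ by
\[
(H_t)_{uv}:=a^e_{\mathsf n_e(t)\wedge n},\qquad\text{and set}\qquad G_t:=(H_t-z_t)^{-1}.
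\]
Then $G_0=m$, and we may take $h_{uv}=a^e_n$. Let $\tau_0$ be the minimum of $1$ and the first
time at which some clock has rung $n$ times.

For $t<\tau_0$, let $X=X_e$ be the increment that $H_t$ would receive if the clock $e$ rang now.
It is Hermitian and supported on $e\times e$, and $\|X\|\le2b$. Write $S_e:=S_{uv}$ and
\[
\J[\varphi(X)]:=n\sum_e\E\big[\varphi(X_e)\,\big|\,\text{the past at time }t\big].
\]
By Lemma \ref{l.emb}, for weights $c_e$ and matrices $C$ determined by the past,
\begin{equation}\label{J}
\J[X]=0,\qquad\J\big[\|X\|^2c_e\big]=\sum_eS_ec_e,\qquad
\cS[C]_{uv}:=\J[XCX]_{uv}=\delta_{uv}(S\dg C)_u+\beta_{uv}C_{vu}.
\end{equation}
Here $\beta_{uu}:=0$ and $\beta_{uv}:=\J[X_{uv}^2]$ for $u\ne v$. The $\beta_{uv}$ are random,
and we only use that $|\beta_{uv}|\le S_{uv}$.

\subsection{A maximal inequality}
For a smooth function $\cF(t,H)$, let
\[
\Delta\cF:=\cF(t,H_t+X)-\cF(t,H_t),\qquad\cD\cF:=\partial_t\cF+\J[\Delta\cF].
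\]
Up to time $\tau_0$, the process $\cF(t,H_t)-\int_0^t\cD\cF\,ds$ is a martingale.

\begin{lem}\label{l.max}
Let $\cF$ take values in matrices with at most $N$ rows and columns. Let $\sA_t,\sA_t'$ be
deterministic continuous positive semidefinite matrices of norm at most $N$. Let $a>0$ be
deterministic, and let $\sigma\le\tau_0$ be a stopping time. Suppose that
$\|\cF(0,0)\|\lesssim a$ and that, for $t<\sigma$,
\[
\|\cD\cF+\sA\cF+\cF\sA'\|\lesssim\frac a{\omega_t},\qquad\|\Delta\cF\|\lesssim a,\qquad
\big\|\J[\Delta\cF\,\Delta\cF^*]\big\|+\big\|\J[\Delta\cF^*\Delta\cF]\big\|\lesssim\frac{a^2}{\omega_t}.
\]
Then $\sup_{t\le\sigma}\|\cF(t,H_t)\|\lesssim\ell a$ w.h.p.
\end{lem}

\begin{proof}
We use the matrix Freedman inequality \cite[Corollary 1.3]{Tr}. If a $d_1\times d_2$ matrix
martingale starts at $0$, has increments of norm at most $R$, and has row and column predictable
quadratic variations of norm at most $V$, then its norm ever exceeds $x$ with probability at
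most $(d_1+d_2)\exp(-\frac{x^2/2}{V+Rx/3})$. The inequality extends to our processes, whose jump
rate is bounded and whose variation rates have deterministic bounds. Indeed, partition the time
interval, stop each increment at the first jump within its cell, and let the mesh tend to zero.

Fix $t\in[0,1]\cap N^{-1}\mathbb Z$. For $s\le t$, solve $\partial_sC_s=C_s\sA_s$ and
$\partial_sC'_s=\sA'_sC'_s$ with $C_t=C'_t=1$. These matrices are contractions. By \eqref{om}, up
to time $t\wedge\sigma$ the process $C_s\cF(s,H_s)C_s'$ has total drift $O(\ell a)$, jumps $O(a)$
and quadratic variations $O(\ell a^2)$. Hence it is $O(\ell a)$ w.h.p., for all such $t$ at once.
Given $s\le\sigma$, choose $t$ with $0\le t-s\le1/N$. Then $C_s$ and $C'_s$ have bounded
inverses, and the claim follows.
\end{proof}

\section{Preliminary estimates}\label{s.pre}

We now drop the index $t$. In particular, $\eta$ means $\eta_t$.

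\subsection{The norms}
Let $\Theta:=(\omega+tL)^{-1}=(|m|^{-2}-tS)^{-1}$, so that $\partial_t\Theta=\Theta S\Theta$. The
entries of $\Theta$ are nonnegative and increase with $t$, and its row sums are $1/\omega$. The
matrix $S\Theta_1S$ is positive semidefinite, $\omega_1\ge\eta_*$, and
$\Theta_1S=|m|^2(S+S\Theta_1S)$. Therefore
\begin{equation}\label{Th}
\|S\Theta S\|_{\max}\le g,\qquad\|\Theta S\|_{\max}\le\Psi^2 .
\end{equation}
Define $K^0:=\omega^{-1}-\Theta=t\omega^{-1}L\Theta$, and a pair of dual norms by
\[
\cN:=\omega^{-1}(\omega_1+L)\Theta,\qquad\|f\|_+:=\|\cN^{1/2}f\|,\qquad\|w\|_-:=\|\cN^{-1/2}w\| .
\]
All these matrices are functions of $S$, hence they commute. The reason for the choice of $\cN$
is that
\begin{equation}\label{A}
\partial_t\cN^{-1/2}+\cN^{-1/2}S\Theta=-\sA\,\cN^{-1/2},\qquad
\sA:=\tfrac12(\omega^{-1}-S\Theta),\qquad0\le\sA\le N .
\end{equation}
This follows from $\partial_t\cN=(\omega^{-1}+S\Theta)\cN$ and $\|S\Theta\|\le1/\omega$.

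\begin{lem}\label{l.norm}
We have $0\le K^0\le\cN\le2/\omega$ and $L\lesssim\omega\cN$. Moreover,
\begin{equation}\label{nash}
\|w\|_-^2\lesssim\omega\|w\|^2+\omega^2g\|w\|_1^2 .
\end{equation}
If $\pi$ is a nonnegative vector with $\|\pi\|_1\lesssim1/\omega$ and
$\|\pi\|_\infty\lesssim\theta^2$, where $\theta\ge\Psi$, then
\begin{equation}\label{mult}
\|\pi^{1/2}w\|_-\lesssim\theta\sqrt\omega\,\|w\|,\qquad\|\pi^{1/2}f\|\lesssim\theta\sqrt\omega\,\|f\|_+ .
\end{equation}
\end{lem}

\begin{proof}
Since $0\le L\le2$, we have $tL\le\omega_1+L\le2\omega+tL$ and $\Theta\gtrsim1$. This gives the
first claims. Next,
\[
\cN^{-1}=\omega(\omega+tL)\Theta_1\le\omega+\omega^2\Theta_1,\qquad
\Theta_1-S\Theta_1S=(1+S)L\Theta_1\le2 .
\]
Together with \eqref{Th}, this proves \eqref{nash}. The first bound in \eqref{mult} follows from
\eqref{nash} and the Cauchy--Schwarz inequality. The second is its dual.
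\end{proof}

\subsection{The bootstrap assumption}
By Ward's identity,
\[
\Gamma:=GG^*=G^*G=\frac{\Im G}\eta,\qquad r_x:=\Gamma_{xx}=\sum_yP_{xy}=\sum_yP_{yx}.
\]
Set
\[
K:=r-P,\qquad Z:=\cN^{-1/2}(K-K^0)\cN^{-1/2},\qquad\Lambda:=\|G-m\|_{\max},\qquad\Phi:=\ell^4\Psi\le\ell^{-26}.
\]
The matrix $K$ is real, but it need not be symmetric. At time $0$ we have $\Lambda=0$ and $Z=0$.
Define the stopping time
\begin{equation}\label{tau}
\tau:=\tau_0\wedge\inf\big\{t:\ \Lambda_t\ge\Phi\ \text{ or }\ \|Z_t\|\ge\Phi^{1/2}\big\}.
\end{equation}
In Sections \ref{s.pre}--\ref{s.av}, all pointwise estimates are for $t<\tau$. For such $t$,
\[
\|G\be_x\|^2=\|G^*\be_x\|^2=r_x=\frac{1+O(\Phi)}\omega,\qquad
|\Gamma_{xy}|\lesssim\frac\Phi\omega\quad(x\ne y),\qquad\|G\|\lesssim\frac1\omega .
\]
Since $\phi_x$ is a probability vector with entries at most $b^2$,
\begin{equation}\label{block}
\|\phi_x^{1/2}G\phi_y^{1/2}\|_{\HS}\lesssim\Phi,\qquad
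\|\phi_x^{1/2}G\|_{(4)}^2=\|\phi_x^{1/2}G^*\|_{(4)}^2=\|\phi_x^{1/2}\Gamma\phi_x^{1/2}\|_{\HS}\lesssim\frac\Phi\omega .
\end{equation}
The second bound holds a fortiori for the operator norm.

Call a matrix $C$ \emph{small} if $|C_{uv}|\lesssim\Phi(\delta_{uv}+S_{uv})$. Schur's test then
gives $\|C\|\lesssim\Phi$.

\begin{lem}\label{l.comm}
Let $f$ be real with $\|f\|_+\le1$, and let $C$ be small. Then
\begin{gather}
\|[f,G]\|_{\HS}\lesssim1,\qquad\|Kf\|+\|K^Tf\|\lesssim\omega^{-1/2},\qquad
\sum_{u,v}S_{uv}(\nabla_{uv}f)^2\lesssim\omega,\label{f}\\
\|[f,G^*CG]\|_{\HS}\lesssim\Phi/\omega .\label{fC}
\end{gather}
\end{lem}

\begin{proof}
Let $B=[f,G]$. We have $\|B\|_{\HS}^2=2\la f,Kf\ra$ and $\sum S_{uv}(\nabla_{uv}f)^2=2\la f,Lf\ra$.
Also $\|\cN^{-1/2}K\cN^{-1/2}\|\le1+\|Z\|\le2$. So \eqref{f} follows from Lemma \ref{l.norm}.

For \eqref{fC}, write $[f,G^*CG]=-B^*CG+G^*CB+G^*[f,C]G$. The first two terms are
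$O(\Phi/\omega)$. For the third, let $c_{uv}:=\Phi S_{uv}|\nabla_{uv}f|$ and
$\bar c_u:=\sum_vc_{uv}$. Then $\|\bar c\|^2\lesssim\Phi^2\omega$ by \eqref{f}, and
\[
\|G^*[f,C]G\|_{\HS}^2\lesssim\sum_{u,v,u',v'}c_{uv}c_{u'v'}|\Gamma_{uu'}||\Gamma_{vv'}|
\le\sum_{u,u'}\bar c_u\bar c_{u'}|\Gamma_{uu'}|^2\le\|\bar c\|^2\max_u(\Gamma^2)_{uu}.
\]
Finally, $(\Gamma^2)_{uu}\le\|\Gamma\|r_u\lesssim\omega^{-3}$.
\end{proof}

\subsection{The effect of one jump}
For $s\in[0,1]$, the resolvent expansion gives
\[
\widehat G_s:=(H_t+sX-z_t)^{-1}=G-GY_sG,\qquad Y_s:=sX\sum_{k\ge0}(-sGX)^k .
\]
Only the $e\times e$ block of $G$ enters $Y_s$, and this block is bounded. So the series
converges, $Y_s$ is supported on $e\times e$, $\|Y_s\|\lesssim\|X\|$, and
$\|\partial_s^jY_s\|\lesssim\|X\|^j$ for $j=1,2$. Write $Y:=Y_1=X-XGX+O(\|X\|^3)$. Since
$\partial_tG=-mG^2$,
\begin{equation}\label{DG}
\Delta G=-GYG,\qquad\cD G=G\cV'G,\qquad\cV':=-m-\J[Y],\qquad\cV:=\cS[G]-m .
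\end{equation}
By \eqref{J}, $|\cV_{uv}|\le\Lambda(\delta_{uv}+S_{uv})$ and
$|(\cV'-\cV)_{uv}|\lesssim b(\delta_{uv}+S_{uv})$. Thus both $\cV$ and $\cV'$ are small.

\begin{lem}\label{l.dg}
For any matrix $C$, and any $Y'$ supported on $e\times e$,
\begin{equation}\label{dg1}
\|\dg(CY'G)\|_-\lesssim\sqrt\omega\,\|Y'\|\sum_{i\in e}\|C\be_i\| .
\end{equation}
If $C$ depends neither on $e$ nor on $X$, then
\begin{equation}\label{dg2}
\J\big[\|\dg(CYG)\|_-^2\big]\lesssim\omega\,\Phi^2\|C\|_{\HS}^2 .
\end{equation}
\end{lem}

\begin{proof}
The vector $\dg(CY'G)$ is a combination of the vectors $(C_{yi}G_{ky})_y$ with $i,k\in e$. So
\eqref{dg1} is \eqref{mult} with $\pi_y=P_{ky}$ and $\theta=1$. By \eqref{dg1} and \eqref{J},
the difference $Y-X=O(\|X\|^2)$ contributes $O(\omega b^2\|C\|_{\HS}^2)$ to \eqref{dg2}. For $X$
itself we must bound $\sum_{u,v}S_{uv}\|(C_{yu}G_{vy})_y\|_-^2$. Apply \eqref{mult} with
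$\theta=\Phi$ to the coordinates $y\ne v$, and with $\theta=1$ to the coordinate $y=v$. This gives
\[
\|(C_{yu}G_{vy})_y\|_-^2\lesssim\omega\Phi^2\|C\be_u\|^2+\omega|C_{vu}|^2 .
\]
Now sum, using $\sum_vS_{uv}=1$ in the first term and $S_{uv}\le b^2$ in the second.
\end{proof}

\section{Estimate of the Dirichlet form}\label{s.K}

\begin{pro}\label{p.K}
We have $\sup_{t\le\tau}\|Z_t\|\lesssim\ell\Phi$ w.h.p.
\end{pro}

In this section $f,f'$ are real vectors with $\|f\|_+,\|f'\|_+\le1$ at the time considered. They
are held fixed in all differentiations. We write
\[
B:=[f,G],\quad B':=[f',G],\quad F:=G^*fG,\quad F':=Gf'G^*,
\]
\[
\cK:=\la f,Kf'\ra=\Tr(ff'\Gamma)-\Tr(fGf'G^*).
\]

\subsection{The first derivative}
The Cayley transform $U:=1+2\ii\eta G$ is unitary, and $U^*G=GU^*=G^*$. Expanding $U$ gives
$4\eta^2\cK=\Tr(ff')-\Tr(fUf'U^*)$. The derivative of $U$ with respect to $H$ in a Hermitian
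direction $C$ is $\partial_CU=-2\ii\eta\,UG^*CG$. Hence
\[
\partial_C\Tr(fUf'U^*)=2\ii\eta\Tr\big(U^*fU\,[f',G^*CG]\big).
\]
Here $U^*fU=f+2\ii\eta U^*B$, and the term $f$ drops out because it commutes with $f'$. We obtain
the identity
\begin{equation}\label{key}
\partial_C\cK=\Tr\big(U^*B\,[f',G^*CG]\big),
\end{equation}
valid at every Hermitian matrix. By Lemma \ref{l.comm}, its right side is $O(\Phi/\omega)$
whenever $C$ is small.

\subsection{The drift to second order}
Let $\cD_2:=\partial_t+\frac12\J[\partial_X^2]$.

\begin{lem}\label{l.D2}
We have $\cD_2\cK=\big\la f,\big(\omega^{-2}-(\omega^{-1}-K)S(\omega^{-1}-K)\big)f'\big\ra+O(\Phi/\omega)$.
\end{lem}

\begin{proof}
We use $\cD_2G=G\cV G$, $\Gamma=\Im G/\eta$ and $\partial_t\eta=-\eta/\omega$. They give
\begin{equation}\label{D2a}
\cD_2\cK=\omega^{-1}\Tr(ff'\Gamma)-\Tr(\cS[F']F)
+\Big\{\eta^{-1}\Im\Tr(\cV Gff'G)-2\Re\Tr(\cV Gf'F)\Big\}.
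\end{equation}
Decompose $\cV=\Re\cV+\ii\eta\cW$, where $\cW=\cS[\Gamma]-\omega^{-1}$ is Hermitian and
$\|\cW\|\lesssim\Phi/\omega$. The contribution of $\Re\cV$ to the braces is
$-\partial_{\Re\cV}\cK$, which is $O(\Phi/\omega)$ by \eqref{key}. The contribution of
$\ii\eta\cW$ is $\Re\Tr(\cW Gf'U^*fG)$. Substituting $fG=B+Gf$ and then $Gf'=f'G-B'$, we find
\[
Gf'U^*fG=Q-B'U^*B,\qquad Q:=F'f+f'F-f'\Gamma f .
\]
By \eqref{f}, $\Tr(\cW B'U^*B)=O(\Phi/\omega)$. Also $\Tr Q=\Tr(ff'\Gamma)-2\cK$. So \eqref{D2a}
becomes
\begin{equation}\label{D2b}
\cD_2\cK=\frac2\omega\cK+\Tr(\cS[\Gamma]\Re Q)-\Tr(\cS[F']F)+O(\Phi/\omega)
=\frac2\omega\cK+\Sigma_S+\Sigma_\beta+O(\Phi/\omega),
\end{equation}
where, by \eqref{J},
\[
\Sigma_S:=\sum_{u,v}S_{uv}\big(r_vQ_{uu}-F'_{vv}F_{uu}\big),\qquad
\Sigma_\beta:=\sum_{u\ne v}\beta_{uv}\big(\Gamma_{vu}(\Re Q)_{vu}-F'_{vu}F_{vu}\big).
\]

Let $k:=K^Tf$ and $k':=Kf'$. Then $F_{uu}=r_uf_u-k_u$, $F'_{uu}=r_uf'_u-k'_u$, and
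$Q_{uu}=r_uf_uf'_u-f_uk'_u-f'_uk_u$. Using the symmetry of $S$, we get
\[
\Sigma_S=\sum_{u,v}S_{uv}\Big(\tfrac12r_ur_v\nabla_{uv}f\,\nabla_{uv}f'-k_ur_v\nabla_{uv}f'-k'_ur_v\nabla_{uv}f-k_uk'_v\Big).
\]
By \eqref{f} and the Cauchy--Schwarz inequality, replacing each $r_u$ and $r_v$ by $1/\omega$
costs $O(\Phi/\omega)$. Hence
\[
\Sigma_S=\big\la f,\big(\omega^{-2}L-\omega^{-1}(KL+LK)-KSK\big)f'\big\ra+O(\Phi/\omega).
\]
Adding $2\cK/\omega$ and using $L=1-S$ produces the main term of the lemma.

It remains to bound $\Sigma_\beta$. Put $\mathring F:=F-\frac12(f\Gamma+\Gamma f)$ and
$\mathring F':=F'-\frac12(f'\Gamma+\Gamma f')$. We have
\[
2(\Re Q)_{vu}=(f_u+f_v)F'_{vu}+(f'_u+f'_v)F_{vu}-(f_uf'_v+f_vf'_u)\Gamma_{vu},
\]
and therefore
\[
\Sigma_\beta=\sum_{u\ne v}\beta_{uv}\Big(\tfrac14\Gamma_{vu}^2\nabla_{uv}f\,\nabla_{uv}f'-\mathring F_{vu}\mathring F'_{vu}\Big).
\]
The first part is $O(\Phi^2/\omega)$ by \eqref{f}. For the second, note that
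$\mathring F=\Re(G^*B)$ and $\mathring F'=-\Re(GB'^*)$. By \eqref{block},
\[
\sum_{u,v}S_{uv}|(G^*B)_{vu}|^2=\sum_u\|\phi_u^{1/2}G^*B\be_u\|^2\lesssim\frac\Phi\omega\|B\|_{\HS}^2\lesssim\frac\Phi\omega,
\]
and likewise for $GB'^*$. Thus $\Sigma_\beta=O(\Phi/\omega)$.
\end{proof}

\subsection{The remainder in the drift}
For $e=\{u,v\}$ define the local energy $q_e\ge0$ by
\[
q_e^2:=\frac{(\nabla_{uv}f)^2}\omega+\sum_{i\in e}\Big(\|B\be_i\|^2+\|B^*\be_i\|^2+\eta^2\|B^*G\be_i\|^2\Big),
\]
and define $q'_e$ in the same way from $f'$. By \eqref{f}, $\sum_eS_eq_e^2\lesssim1$. If $Y'$ is
supported on $e\times e$, the Leibniz rule for commutators gives
\begin{equation}\label{q}
\|[f,GY'G]\|_{\HS}+\|[f,G^*Y'G]\|_{\HS}+\eta\|G^*Y'G^*B\|_{\HS}\lesssim\|Y'\|\,q_e/\sqrt\omega .
\end{equation}

\begin{lem}\label{l.D3}
We have $(\cD-\cD_2)\cK=O(\Phi/\omega)$.
\end{lem}

\begin{proof}
Let $\varphi(s):=\frac d{ds}\cK(H_t+sX)$. Since $\J[X]=0$, Taylor's formula gives
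\[
(\cD-\cD_2)\cK=\frac12\int_0^1(1-s)^2\,\J[\varphi''(s)]\,ds .
\]
By \eqref{key}, $\varphi(s)=\Tr\big(T_s[f',G^*\widetilde Y_sG]\big)$, where
\[
T_s:=\widehat U_s^*[f,\widehat G_s],\qquad\widehat U_s:=U-2\ii\eta GY_sG,\qquad
\widetilde Y_s:=(1-Y_s^*G^*)X(1-GY_s).
\]
The matrix $\widehat U_s$ is unitary and $\widetilde Y_s$ is supported on $e\times e$. For
$j=0,1,2$ we have $\|\partial_s^j\widehat U_s\|\lesssim\|X\|^j$ and
$\|\partial_s^j\widetilde Y_s\|\lesssim\|X\|^{j+1}$. Moreover,
\[
T_s-T_0=2\ii\eta\,G^*Y_s^*G^*B-\widehat U_s^*[f,GY_sG].
\]
So \eqref{q} yields $\|\partial_s^j(T_s-T_0)\|_{\HS}\lesssim\|X\|^jq_e/\sqrt\omega$ for $j=0,1,2$.
Applying \eqref{q} also to $f'$, we obtain
\[
\varphi''(s)=\Tr\big(U^*B\,[f',G^*(\partial_s^2\widetilde Y_s)G]\big)+O\big(\|X\|^3q_eq'_e/\omega\big).
\]
Now apply $\J$. The matrix $\J[\partial_s^2\widetilde Y_s]$ is small, so the first term gives
$O(\Phi/\omega)$ by Lemma \ref{l.comm}. The second gives
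$O(b\omega^{-1}\sum_eS_eq_eq_e')=O(b/\omega)$.
\end{proof}

\subsection{Summing up: Proof of Proposition \ref{p.K}}
We have $\omega^{-1}-K=\Theta-(K-K^0)$ and $\partial_tK^0=\omega^{-2}-\Theta S\Theta$. Lemmas
\ref{l.D2} and \ref{l.D3} hold for all $f,f'$. Together with \eqref{A}, they give, in operator
norm,
\[
\cD Z+\sA Z+Z\sA=-Z\cN SZ+O(\Phi/\omega)=O(\Phi/\omega).
\]
In the last step we used $\|Z\|^2\le\Phi$ and $\cN\le2/\omega$.

For the jumps, start from $(K^Tf)_y=\sum_xP_{xy}(f_y-f_x)$. By \eqref{DG},
\[
\Delta K^Tf=2\Re\dg(B^*GYG)-\dg\big([f,GYG]^*GYG\big).
\]
Apply Lemma \ref{l.dg} to the first term with $C=B^*G$. Its $\|\cdot\|_-$-norm is $O(b)$, and
$\J$ of the squared norm is $O(\Phi^2/\omega)$. By \eqref{dg1}, the second term has norm
$O(\|X\|\,\|[f,GYG]\|)$. From \eqref{mult} with $\theta=1$ we get
$\|fG\be_i\|+\|fG^*\be_i\|\lesssim\sqrt\omega$. Combining this with \eqref{q},
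\[
\|[f,GYG]\|\lesssim\|X\|\min\{1,q_e/\sqrt\omega\}.
\]
Consequently
\[
\|\Delta K^Tf\|_-\lesssim b,\qquad\J\big[\|\Delta K^Tf\|_-^2\big]\lesssim\Phi^2/\omega .
\]
Taking the supremum over $f$ gives $\|\Delta Z\|\lesssim b$ and
$\|\J[\Delta Z\,\Delta Z^T]\|\lesssim\Phi^2/\omega$. Replacing $H_t$ by $H_t^T$ transposes $P$,
$K$ and $Z$ and preserves all hypotheses. So the same bound holds for
$\J[\Delta Z^T\Delta Z]$. Lemma \ref{l.max} with $a=\Phi$ completes the proof. \qed

\section{Local averages of the Green's function}\label{s.av}

\begin{pro}\label{p.av}
We have $\sup_{t\le\tau}\|S(P_t-\Theta_t)S\|_{\max}\lesssim\ell^2\Phi^{5/2}$ w.h.p.
\end{pro}

Set $\mu:=\ell\Phi^{3/2}\le\Phi$. Call a vector $w$ \emph{flat} if $\|w\|_\infty\lesssim\Phi^2$ and
$\|w\|_1\lesssim1/\omega$. By \eqref{nash}, a flat vector satisfies
\begin{equation}\label{flat}
\|w\|\lesssim\Phi/\sqrt\omega,\qquad\|w\|_-\lesssim\Phi,\qquad\|w\|_+\lesssim\Phi/\omega .
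\end{equation}
The vectors $P\phi_x$, $P^T\phi_x$ and, by \eqref{Th}, $\Theta\phi_x$ are flat. The matrices $S$
and $\omega P^T$ map flat vectors to flat vectors.

\subsection{Averaging over one index}

\begin{lem}\label{l.col}
W.h.p., $\|(P-\Theta)\phi_x\|+\|(P^T-\Theta)\phi_x\|\lesssim\mu/\sqrt\omega$ for all $x$ and all
$t\le\tau$.
\end{lem}

\begin{proof}
By transposition it suffices to treat $P^T$. Let $\phi:=\phi_x$, $F:=G^*\phi G\ge0$ and
$p:=\dg F=P^T\phi$. Note that $|F_{uv}|^2\le p_up_v$. From \eqref{DG},
\begin{equation}\label{Dp}
\Delta p=-2\Re\dg(FYG)+\dg(G^*Y^*FYG),\qquad\cD p=P^TSp+w_1+w_2+w_3 .
\end{equation}
Here $w_1:=2\Re\dg(F\cV'G)$, the vector $w_2$ is the $\beta$-part of $\dg(G^*\cS[F]G)$, and
$w_3:=\dg(G^*\J[Y^*FY-XFX]G)$.

Since $|w_1(y)|\le2\sqrt{p_y}\,\|\phi^{1/2}G\cV'G\be_y\|$, the bound \eqref{mult} with $\pi=p$
gives
\[
\|w_1\|_-\lesssim\Phi\sqrt\omega\,\|\phi^{1/2}G\|_{\HS}\|\cV'G\|\lesssim\Phi^2/\omega .
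\]
For real $f$ with $\|f\|_+\le1$, two applications of the Cauchy--Schwarz inequality and
\eqref{block} give
\begin{align*}
|\la f,w_2\ra|&\le\sum_{u,v}S_{uv}\sqrt{p_up_v}\,|(GfG^*)_{vu}|
\le\sum_u\sqrt{p_u(Sp)_u}\;\|\phi_u^{1/2}G\|\,\|fG^*\be_u\|\\
&\lesssim\frac{\Phi^{1/2}}\omega\Big(\sum_y(P^Tp)_yf_y^2\Big)^{1/2}\lesssim\frac{\Phi^{3/2}}\omega .
\end{align*}
The last step is \eqref{mult} with $\pi=\omega P^Tp$. Next, $Y^*FY-XFX$ is supported on
$e\times e$ and has norm $O(\|X\|^3(p_u+p_v))$. So $|w_3|\lesssim b\,P^T(p+Sp)$ entrywise, and
$\|w_3\|_-\lesssim b\Phi/\omega$ by \eqref{flat}. Finally,
$P^T-\Theta=(r-\omega^{-1})-(K-K^0)^T$, whence
\[
\|(P^T-\Theta)Sp\|_-\lesssim\Phi^2/\omega+\|Z\|\,\|Sp\|_+\lesssim\Phi^{3/2}/\omega .
\]
The vector $\cF:=\cN^{-1/2}(p-\Theta\phi)$ vanishes at time $0$. By \eqref{A} and the bounds
above, $\|\cD\cF+\sA\cF\|\lesssim\Phi^{3/2}/\omega$.

We turn to the jumps. We have $\|F\be_u\|^2\le\|p\|_1p_u\lesssim\Phi^2/\omega$, and
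$\|F\|_{\HS}\lesssim\Phi/\omega$ by \eqref{block}. So Lemma \ref{l.dg} gives
\[
\|\dg(FYG)\|_-\lesssim b\Phi,\qquad\J\big[\|\dg(FYG)\|_-^2\big]\lesssim\Phi^4/\omega .
\]
By \eqref{dg1} with $C=G^*Y^*F$, the other term of $\Delta p$ has norm $O(\|X\|^2(p_u+p_v))$.
This is $O(b^2\Phi^2)$, and $\J$ of its square is $O(b^2\|p\|^2)=O(\Phi^4/\omega)$. Lemma
\ref{l.max} with $a=\Phi^{3/2}$ now gives $\|\cF\|\lesssim\mu$. The claim follows from
$\cN\le2/\omega$.
\end{proof}

\subsection{The operator norm of a block}
Fix $x,y$, and set
\[
A:=\phi_x^{1/2}G,\qquad A':=G\phi_y^{1/2},\qquad\Xi:=\phi_x^{1/2}G\phi_y^{1/2},\qquad
F:=A^*A,\qquad F':=A'A'^*.
\]
The vectors $p:=\dg F=P^T\phi_x$ and $p':=\dg F'=P\phi_y$ are flat. By \eqref{DG}, we have
$\Delta\Xi=-AYA'$ and $\cD\Xi=A\cV'A'$. H\"older's inequality and \eqref{block} give
\begin{equation}\label{Xi1}
\|\cD\Xi\|_{\HS}\le\|A\|_{(4)}\|\cV'\|\,\|A'\|_{(4)}\lesssim\Phi^2/\omega .
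\end{equation}
Moreover,
\begin{equation}\label{Xi2}
\|\Delta\Xi\|_{\HS}^2\lesssim\|X\|^2(p_u+p_v)(p'_u+p'_v)\lesssim b^2\Phi^4,\qquad
\J\big[\|\Delta\Xi\|_{\HS}^2\big]\lesssim\|p\|\,\|p'\|\lesssim\Phi^2/\omega .
\end{equation}

\begin{lem}\label{l.op}
W.h.p., $\|\phi_x^{1/2}G\phi_y^{1/2}\|\lesssim\mu$ for all $x,y$ and all $t\le\tau$.
\end{lem}

\begin{proof}
As quadratic forms, $YF'Y^*\lesssim\Phi^2\|X\|^2\sum_{i\in e}\be_i\be_i^*$. Hence
$\J[\Delta\Xi\,\Delta\Xi^*]\lesssim\Phi^2AA^*\lesssim\Phi^3/\omega$ by \eqref{block}. The same
holds for $\J[\Delta\Xi^*\Delta\Xi]$. At time $0$, $\|\Xi\|\le b^2$. In view of \eqref{Xi1} and
\eqref{Xi2}, Lemma \ref{l.max} applies with $\sA=\sA'=0$ and $a=\Phi^{3/2}$.
\end{proof}

\subsection{Summing up: Proof of Proposition \ref{p.av}}
Let $\sigma$ be the minimum of $\tau$ and the first time at which a bound of Lemma \ref{l.col} or
Lemma \ref{l.op} fails. Then $\sigma=\tau$ w.h.p. Let $t<\sigma$. We have
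$(SPS)_{xy}=\|\Xi\|_{\HS}^2$, and by \eqref{block} and \eqref{Xi1},
\[
\cD\|\Xi\|_{\HS}^2=2\Re\Tr(\Xi^*\cD\Xi)+\J\big[\|AYA'\|_{\HS}^2\big]
=\la p,Sp'\ra+\sum_{u,v}\beta_{uv}F'_{vu}F_{vu}+O(\Phi^3/\omega).
\]
Here we replaced $Y$ by $X$, at a cost $O(b\|p\|\,\|p'\|)$. By Lemma \ref{l.op},
\[
\sum_{u,v}S_{uv}|F_{vu}|^2=\sum_u\big\|\phi_u^{1/2}G^*\phi_x^{1/2}A\be_u\big\|^2\lesssim\mu^2\|p\|_1\lesssim\mu^2/\omega,
\]
and likewise for $F'$. By Lemma \ref{l.col} and \eqref{flat},
\[
\la p,Sp'\ra=\la\Theta\phi_x,S\Theta\phi_y\ra+O(\mu\Phi/\omega)=\partial_t(S\Theta S)_{xy}+O(\mu\Phi/\omega).
\]
Thus $\cF:=(S(P-\Theta)S)_{xy}$, which vanishes at time $0$, satisfies
$|\cD\cF|\lesssim\mu\Phi/\omega$. Since $\Delta\Xi$ has rank at most two,
\[
|\Delta\cF|\lesssim\big(\|\Xi\|+\|\Delta\Xi\|_{\HS}\big)\|\Delta\Xi\|_{\HS}\lesssim\mu\|\Delta\Xi\|_{\HS}.
\]
By \eqref{Xi2}, Lemma \ref{l.max} applies with $\sA=\sA'=0$ and $a=\mu\Phi$. It gives
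$|\cF|\lesssim\ell\mu\Phi=\ell^2\Phi^{5/2}$. \qed

\section{From local averages to single entries}\label{s.entry}

This section follows \cite{EKYY,EKYY2}. It does not use the stopping time.

\begin{lem}\label{l.stab}
We have $\|(1-tm^2S)^{-1}\|_{\infty\to\infty}\lesssim\ell$ for all $t\in[0,1]$.
\end{lem}

\begin{proof}
Let $\lambda\in\operatorname{Spec}S$ and $\zeta:=\sqrt{t|\lambda|}$. If $\lambda\ge0$, then
\[
|1-tm^2\lambda|=|m|^2|m^{-1}-\zeta|\,|m^{-1}+\zeta|\gtrsim(\Im m^{-1})^2\gtrsim1 .
\]
If $\lambda<0$, the same factorization with $\ii\zeta$ gives the lower bound
$c(\Re m^{-1})^2\gtrsim E^2$, and we also have the lower bound $1+\lambda$. By the definition of
$I_\kappa$, $|1-tm^2\lambda|\gtrsim1$ in all cases. The parallelogram law now shows that
$O:=\frac12(1+tm^2S)$ satisfies $\|O\|\le1-c$. Therefore
$\|O^k\|_{\infty\to\infty}\le\min\{1,\sqrt N(1-c)^k\}$. It remains to sum
$(1-tm^2S)^{-1}=\frac12\sum_{k\ge0}O^k$.
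\end{proof}

\begin{pro}\label{p.entry}
W.h.p., for all $t\in[0,1]$ such that $\Lambda_t\le\ell^{-2}$,
\[
\Lambda_t\lesssim\ell^3\|SP_tS\|_{\max}^{1/2}+\ell^{7/2}b .
\]
\end{pro}

\begin{proof}
Take a time grid of mesh $N^{-C}$ with $C$ large. Except with probability $n^2N^{4-C}$, no cell
contains two rings. Then every $H_t$ equals $H_{t'}$ for an adjacent grid point $t'$, and
$\|G_t-G_{t'}\|\le N^{2-C}$. So it suffices to prove the bound at a fixed time, on the event
$\Lambda\le2\ell^{-2}$.

In this proof $h_{xy}$ denotes an entry of $H_t$. These entries are independent, centered and
bounded by $b$. Their variances are $(t+O(n^{-1/2}))S_{xy}$. Let $G^{(x)}$ be the Green's
function of $H_t$ with row and column $x$ deleted, and let $\Lambda_o:=\max_{x\ne y}|G_{xy}|$. For
$u,v,y\ne x$, Schur's formula gives
\begin{equation}\label{schur}
\begin{gathered}
G^{(x)}_{uv}=G_{uv}-\frac{G_{ux}G_{xv}}{G_{xx}},\qquad G_{xy}=-G_{xx}\sum_{u\ne x}h_{xu}G^{(x)}_{uy},\\
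\frac1{G_{xx}}=h_{xx}-z_t-\sum_{u,v\ne x}h_{xu}G^{(x)}_{uv}h_{vx}.
\end{gathered}
\end{equation}
On our event $|G_{xx}|\asymp1$ and $\|G^{(x)}\|_{\max}\lesssim1$. Apply Bernstein's inequality to
the second identity, conditionally on $G^{(x)}$. W.h.p., for $x\ne y$,
\[
P_{xy}\lesssim\ell\sum_{u\ne x}S_{xu}|G^{(x)}_{uy}|^2+\ell^2b^2\lesssim\ell(SP)_{xy}+\ell\Lambda^2P_{xy}+\ell^2b^2 .
\]
The middle term is absorbed by the left side. In the same way,
$P_{uy}\lesssim\ell(PS)_{uy}+\ell^2b^2$ for $u\ne y$. Inserting this into $(SP)_{xy}$, and using
$S_{xy}P_{yy}\lesssim b^2$, we get
\begin{equation}\label{Lo}
\Lambda_o^2\lesssim\ell^2\|SPS\|_{\max}+\ell^3b^2 .
\end{equation}

Consider next the quadratic form in \eqref{schur}. By Bernstein's inequality, its diagonal part
equals $t(S\dg G)_x+O(\ell b+\Lambda_o^2)$ w.h.p. For the part $v<u$, the same inequality bounds
each inner sum $\sum_{v<u}G^{(x)}_{uv}h_{vx}$ by $O(\sqrt\ell\,\max_{u\neq v}|G^{(x)}_{uv}|)$.
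Given $G^{(x)}$, the outer sum over $u$ is a martingale, so it is $O(\ell\Lambda_o)$ w.h.p.\ by
Freedman's inequality. The part $v>u$ is handled in the same way. Let $d:=\dg(G-m)$. Since
$-z_t-tm=1/m$, we obtain
\[
\frac1{G_{xx}}=\frac1m-t(Sd)_x+O(\ell\Lambda_o+\ell b),
\]
and hence $\|(1-tm^2S)d\|_\infty\lesssim\Lambda^2+\ell\Lambda_o+\ell b$. Lemma \ref{l.stab} gives
$\Lambda\lesssim\ell\Lambda^2+\ell^2(\Lambda_o+b)$. The first term is absorbed, and \eqref{Lo}
finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{t.law}}\label{s.proof}

We work on the event where Propositions \ref{p.K}, \ref{p.av} and \ref{p.entry} hold. Since
$\Psi\le\ell^{-30}$, for large $N$ we have
\begin{equation}\label{fin}
\|Z_\tau\|\le C\ell\Phi<\Phi^{1/2},\qquad\|S(P_\tau-\Theta_\tau)S\|_{\max}\le C\ell^{12}\Psi^{5/2}\le\Psi^2 .
\end{equation}
By \eqref{Th}, it follows that $\|SP_\tau S\|_{\max}\le2\Psi^2$. A jump changes the entries of
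$G$ by $O(b)$, so $\Lambda_\tau\le\Phi+O(b)\le\ell^{-2}$. Proposition \ref{p.entry} then yields
\begin{equation}\label{fin2}
\Lambda_\tau\le C\ell^{7/2}\Psi<\Phi .
\end{equation}
If $\tau<\tau_0$, right continuity would force one of the two inequalities in \eqref{tau} to hold
at time $\tau$. Hence $\tau=\tau_0$.

It remains to pass from $H_{\tau_0}$ to $H$. The time of the $n$-th ring of a clock has mean $1$
and variance $1/n$, so $\E(1-\tau_0)\le N^2n^{-1/2}$. The clocks are independent of the
martingales $a^e$, and $\E\,\mathsf n_e(\tau_0)=n\E\tau_0$ by optional stopping. Therefore
\[
\E\|H-H_{\tau_0}\|_{\HS}^2=N\,\E(1-\tau_0)\le N^3n^{-1/2}.
\]
By Markov's inequality and the choice of $n$, both $1-\tau_0$ and $\|H-H_{\tau_0}\|$ are at most
$N^{-10}$ with probability at least $1-N^{-D-1}$. Since $\eta_*\ge1/N$, on this event
\[
\|(H-z_*)^{-1}-G_{\tau_0}\|+\|\Theta_1-\Theta_{\tau_0}\|\lesssim N^{-8}.
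\]
As $\Psi\ge N^{-1/2}$, the bounds \eqref{fin2} and \eqref{fin} imply \eqref{law} and
\eqref{diff}. \qed

\section{Further comments}\label{s.com}

\noindent$\bullet$ (The logarithms) We have not optimized the powers of $\log N$. For the
Gaussian block models, the conditions on the band width in \cite{GR} ($\sd=1$) and \cite{LY}
($\sd=2$) are sharper than ours in this respect. Some power is unavoidable in Theorem
\ref{t.law}: by \cite[Theorem 1.5]{LY}, the uniform entrywise law fails in $\sd=2$ for
$\ell^{1/2}\le\sw\le\ell^{1-\varepsilon}$, at a scale where $g(\eta)\to0$. Delocalization at a
fixed band width in $\sd\ge3$ is not proved here.

\smallskip\noindent$\bullet$ (The energy range) We do not treat the spectral edges. For almost
bipartite $S$, the exclusion of $E=0$ enters only in Lemma \ref{l.stab}. The operator $1-m^2S$ is
then nearly singular, and we make no claim at that energy.

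\smallskip\noindent$\bullet$ (Finer properties) The estimate \eqref{diff} is uniform in the two
indices and does not describe the decay of $G_{xy}$ at large distances. For the specific models
they treat, the works \cite{YY,ER,D2,D3} also establish such decay, as well as quantum unique
ergodicity and bulk universality. We do not address these for general profiles.

\end{document}
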